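\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\bR}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ric}{\operatorname{Ric}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Quasisymmetric Uniformization of Spheres with Bounded Weyl Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a counterpart of the Bonk--Kleiner uniformization theorem in every dimension $n\ge4$. Consider a metric on $S^n$ that is Ahlfors regular and satisfies two necessary contractibility conditions. We show that it is quasisymmetric to the round metric, with distortion controlled by these data and by the $L^{n/2}$-norm of the Weyl tensor. This norm need not be small, and nothing is assumed about the Ricci or scalar curvature. When the norm is small we also obtain a differentiable sphere theorem, with dilatation at most $1+C\|W\|_{n/2}$. The proof first constructs almost isothermal coordinates from a conformal gauge and the Bourgain--Brezis estimate. It then enlarges them by a blow-up argument based on the global homeomorphism theorem of Gromov and Zorich.
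\end{abstract}
\maketitle

\section{Introduction}

Let $\eta$ be an increasing homeomorphism of $[0,\infty)$. An embedding $f\colon X\to Y$ of metric spaces is $\eta$-quasisymmetric if
\begin{align*}
\frac{d_Y(f(x),f(y))}{d_Y(f(x),f(z))}\le \eta\left(\frac{d_X(x,y)}{d_X(x,z)}\right)
\end{align*}
for all distinct $x,y,z\in X$. Every smooth metric $g$ on $S^n$ is quasisymmetric to the round metric $g_c$, and the problem is to find what controls $\eta$. We show that for $n\ge4$ the only curvature quantity needed is the conformally invariant Weyl energy
\begin{align*}
\cE(M)=\int_M|W|^{n/2}\,dv_g=\|W\|_{n/2}^{n/2}.
\end{align*}

The first theorem is local. For a metric $g$ on a domain $\Omega\subset\bR^n$ put $\hat g=(\det g)^{-1/n}g$ and
\begin{align*}
\cN(g,\Omega)=\sup_\Omega|\hat g-I|+\|\nabla\hat g\|_{L^n(\Omega)}.
\end{align*}
This quantity is invariant under dilations and depends only on the conformal class of $g$.

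\begin{theorem}\label{thm-local}
For $n\ge4$ there are constants $\delta_0,C>0$ with the following property. Let $g$ be a smooth metric on the closed unit ball $\overline B_1\subset\bR^n$ with $\cN(g,B_1)\le\delta_0$ and $\|W\|_{n/2}\le\epsilon$, where $\epsilon>0$. Then there is a smooth embedding $u\colon\overline B_{1/2}\to B_1$ with $u(0)=0$ and $|u(y)-y|\le1/16$ such that
\begin{align*}
\cN(u^*g,B_{1/2})\le C\epsilon .
\end{align*}
\end{theorem}

The global results assume no coordinates. Let $(M,g)$ be a smooth, complete, connected $n$-manifold of diameter $D\in(0,\infty]$, and let $A\ge2$. We call $(M,g)$ \emph{$A$-admissible} if it is Ahlfors regular and linearly locally contractible, that is, if for all $x\in M$ and all finite $r>0$,
\begin{itemize}
\item[(A1)] $A^{-1}r^n\le|B(x,r)|\le Ar^n$ when $r\le D$;
\item[(A2)] $B(x,r)$ is contractible in $B(x,Ar)$ when $r\le D/A$.
\end{itemize}

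\begin{theorem}\label{thm-small}
For $n\ge4$ and $A\ge2$ there is $\epsilon(n,A)>0$ such that every $A$-admissible $(M^n,g)$ with $\|W\|_{n/2}\le\epsilon(n,A)$ has the following properties.
\begin{itemize}
\item[(i)] If $M$ is closed, then $M$ carries a conformally flat metric. If $M$ is also simply connected, then it is diffeomorphic to $S^n$.
\item[(ii)] If $M$ is closed and simply connected, or if $M$ is noncompact, then there is an $\eta$-quasisymmetric homeomorphism from $(S^n,g_c)$, respectively $\bR^n$, onto $(M,g)$ whose dilatation satisfies
\begin{align*}
K\le1+C\|W\|_{n/2}.
\end{align*}
\end{itemize}
Here $\eta$ depends only on $n$ and $A$, and $C$ only on $n$.
\end{theorem}

For large energy we need one more condition:
\begin{itemize}
\item[(A3)] every loop in $B(x,R)\setminus B(x,r)$ is contractible in $B(x,AR)\setminus B(x,r/A)$ when $0<r<R\le D/A$.
\end{itemize}

\begin{theorem}[Main Theorem]\label{thm-main}
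Let $n\ge4$, and let $g$ be a smooth metric on $S^n$ that satisfies \textup{(A1)--(A3)} and
\begin{align*}
\int_{S^n}|W|^{n/2}\,dv_g\le\Lambda .
\end{align*}
Then there is a $K$-quasiconformal and $\eta$-quasisymmetric homeomorphism $f\colon(S^n,g_c)\to(S^n,g)$, where $K$ and $\eta$ depend only on $n$, $A$ and $\Lambda$.
\end{theorem}

Conditions (A2) and (A3) hold on the round sphere and are quasisymmetric invariants, so they are necessary. Condition (A1) is necessary for bilipschitz equivalence. Examples at the end of the paper show that (A3) cannot be omitted from the Main Theorem, and that small Weyl energy alone does not bound the dilatation. The method also gives a sphere theorem under a lower Ricci bound.

\begin{theorem}\label{thm-ricci}
For $n\ge4$ and $v,D_0>0$ there is $\epsilon>0$ such that the conclusions of Theorem \ref{thm-small} hold for every closed $(M^n,g)$ with $\Ric\ge-(n-1)$, diameter at most $D_0$, volume at least $v$ and $\|W\|_{n/2}\le\epsilon$. Here $\eta$ depends on $n$, $v$ and $D_0$.
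\end{theorem}

These results belong to the problem of recognizing a model space from its metric geometry. Bonk and Kleiner \cite{BK} proved that an Ahlfors $2$-regular, linearly locally contractible $2$-sphere is quasisymmetric to the round one. Semmes \cite{S1} showed that the corresponding statement is false in dimension three. Counterexamples in higher dimensions are due to Heinonen and Wu \cite{HW} and to Pankka and Vellis \cite{PV}. Heinonen and Keith \cite{HKe} obtained parametrizations in all dimensions when a suitable coframe is given. The Main Theorem recovers the Bonk--Kleiner conclusion from a bound on the classical obstruction to isothermal coordinates. Theorem \ref{thm-small} is a stable form of the theorem of Kuiper \cite{Ku} that a closed, simply connected, conformally flat manifold is conformally round.

Our starting point is the work of Chang, Prywes and Yang \cite{CPY}. Following Bonk and Lang \cite{BL} and Bonk, Heinonen and Saksman \cite{BHS}, they estimate the bilipschitz constant of a metric on $S^4$ with positive Yamabe constant. They require smallness of the Weyl energy and of an integral of $Q$-curvature, and their constants also involve the conformal class and the Bach tensor. As in the sphere theorem of Chang, Gursky and Yang \cite{CGY}, the Chern--Gauss--Bonnet formula lets the Weyl tensor control the Ricci tensor, and this is special to dimension four. In higher dimensions the closest results we know assume integral smallness of the Ricci part of the curvature as well; see \cite{CWY,CHL,LL,MR}. Regularity theory for conformal structures is developed in \cite{LS,ACR}.

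The Main Theorem reduces the bilipschitz problem to a conformally flat one. Let $\omega=|J_f|$. Quasisymmetry and (A1) show that $d_g(f(x),f(y))^n$ is comparable to the integral of $\omega$ over $B(x,d_{g_c}(x,y))$. Thus $\omega$ is a strong $A_\infty$ weight in the sense of David and Semmes \cite{DS}. A quasiconformal map with Jacobian comparable to $1$ is bilipschitz. Hence $(S^n,g)$ is bilipschitz to the round sphere, quantitatively, exactly when $\omega$ is comparable to the Jacobian of a quasiconformal self-map of $S^n$. Not every strong $A_\infty$ weight has this property \cite{S2}.

Our hypotheses differ from those of \cite{CPY}, so our theorems do not contain theirs. We do not know whether a positive lower bound for the Yamabe constant can replace admissibility in Theorem \ref{thm-small} when $n\ge5$. We do not treat dimension three.

To prove Theorem \ref{thm-local} we rescale and rotate an orthonormal coframe until its exterior derivative is of the size of $W$ in $L^n$. The second Bianchi identity makes this possible, and Uhlenbeck's theorem \cite{U} supplies the rotation. Coulomb frames are used to build coordinates in \cite{MR}, under a Lorentz space bound on the full curvature tensor. The linear algebra here is that of the conformal deformation complex; compare \cite{CH}. Since $W^{1,n}$ does not embed in $L^\infty$, a Hodge decomposition does not correct the coframe to a closed one with bounded dilatation. The estimate of Bourgain and Brezis \cite{BB} does.

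To prove Theorem \ref{thm-small} we blow up at a point where such coordinates have nearly the smallest radius, as Anderson \cite{An} does for harmonic coordinates. The limit is a conformally flat manifold, although its distance function may be very rough. Volume growth makes it conformally parabolic, and the theorem of Gromov and Zorich identifies it with $\bR^n$. The Main Theorem then follows by an induction on the energy in the manner of Anderson and Cheeger \cite{AC}. The pieces are joined by Gehring's Schoenflies theorem, which holds in every dimension.

Section \ref{sec-prelim} collects facts about quasiconformal maps and differential forms. Theorem \ref{thm-local} is proved in Section \ref{sec-local}. In Section \ref{sec-glue} we glue charts and describe their limits. Theorems \ref{thm-small} and \ref{thm-ricci} are proved in Section \ref{sec-small}, and the Main Theorem in Section \ref{sec-main}.

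\subsection{Notation}
Throughout, $n\ge4$. We write $B_r$ for Euclidean balls about the origin, $B(x,r)$ for metric balls, and $\cA(p;r,R)=\{r<d(p,\cdot)<R\}$. The Weyl energy of a set $U$ is $\cE(U)$. We put $\|h\|_*=\sup|h|+\|\nabla h\|_n$. Constants $C$ depend only on $n$, constants $H$ depend only on $n$ and $A$, and both may change from line to line. We pass to subsequences without changing notation.

\section{Preliminaries}\label{sec-prelim}

\subsection{Quasiconformal Maps}
An embedding or a local homeomorphism $f$ between Riemannian $n$-manifolds is \emph{$K$-quasiconformal} if $f\in W^{1,n}_{\rm loc}$ and $\|Df\|^n\le K|J_f|$ almost everywhere. The least such $K$ is its dilatation. We use the following standard facts \cite{V,R}. The inverse of such an embedding is $K^{n-1}$-quasiconformal, and composition with it multiplies $\int|\nabla u|^n$ by at most $K$. The $K$-quasiconformal embeddings of a domain into $S^n$ with prescribed distinct values at three points form a compact family. The same holds for embeddings into $\bR^n$ normalized at two points. A $1$-quasiconformal map between domains in $S^n$ is M\"obius.

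A manifold is \emph{parabolic} if every compact set admits compactly supported Lipschitz functions equal to $1$ on it with $\int|\nabla u|^n$ arbitrarily small. This is a conformally invariant property.

\begin{theorem}[Gromov, Zorich \cite{Gr,Z}; see also \cite{HP}]\label{thm-zorich}
A quasiconformal local homeomorphism from a connected parabolic manifold of dimension $n\ge3$ to $S^n$ is injective. The complement of its image has zero $n$-capacity, and in particular is totally disconnected.
\end{theorem}

\begin{theorem}[Gehring \cite{Ge}; see also \cite{TV1}]\label{thm-gehring}
A $K$-quasiconformal embedding of $\{1/2<|x|<2\}$ into $S^n$ agrees near the unit sphere with a $K'$-quasiconformal homeomorphism of $S^n$, where $K'=K'(n,K)$.
\end{theorem}

The next lemma is a form of Reshetnyak's stability theorem \cite{R}.

\begin{lemma}\label{lem-stab}
For each $\delta'>0$ there is $\delta>0$ with the following property. Let $\psi_i\colon\Omega\to\bR^n$ be $(1+\delta)$-quasiconformal embeddings that converge locally uniformly to the identity, and let $\Omega'\Subset\Omega$. Then for large $i$ every ball $B\subset\Omega'$ admits a nonzero conformal matrix $a$ with
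\begin{align*}
\fint_B|D\psi_i-a|^n\le(\delta'|a|)^n .
\end{align*}
\end{lemma}

\begin{proof}
Suppose not. Rescale the offending balls to $B_1$ and compose with similarities. This gives $(1+1/k)$-quasiconformal embeddings $\tilde\psi_k$ that violate the inequality and converge uniformly on $\overline B_1$ to the identity. Indeed, if the radii stay bounded below we use $\psi_i\to\id$. If they tend to zero, the rescaled maps are defined on arbitrarily large balls, and a conformal embedding of $\bR^n$ into itself is a similarity. Now
\begin{align*}
\limsup\int_{B_1}\|D\tilde\psi_k\|^n\le\limsup|\tilde\psi_k(B_1)|\le|B_1|.
\end{align*}
By uniform convexity the weak convergence $D\tilde\psi_k\rightharpoonup I$ in $L^n$ is strong, a contradiction.
\end{proof}

For the rest of this subsection $M$ is $A$-admissible. Let $R\ge2r$. The function $u$ that is $0$ on $B(x,r)$, is $1$ off $B(x,R)$, and is affine in $\log d(x,\cdot)$ in between satisfies, by (A1),
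\begin{align}\label{eq-cap}
\int_M|\nabla u|^n\le H\bigl(\log(R/r)\bigr)^{1-n}.
\end{align}

\begin{lemma}\label{lem-conn}
Any two points $y,y'\in B(x,R)\setminus B(x,r)$ can be joined by a path in $B(x,R)\setminus B(x,r/2A)$.
\end{lemma}

\begin{proof}
Choose a compact smooth domain $V$ with $B(x,r/2A)\subset V\subset B(x,r/A)$. Let $U$ be the component of $B(x,R)\setminus V$ containing $y$, and let $\Sigma$ be the part of $\partial V$ adjacent to $U$. If $y'\notin U$, a generic path from $y$ to $y'$ in $B(x,R)$ crosses $\Sigma$ an odd number of times. But by (A2), $\Sigma$ bounds modulo $2$ in $B(x,r)$, which contains neither endpoint. So the number of crossings is even.
\end{proof}

\begin{lemma}\label{lem-qs}
There is $\eta$, depending only on $n$, $A$ and $K$, with the following properties.
\begin{itemize}
\item[(i)] If $\phi\colon\overline B_2\to M$ is a $K$-quasiconformal embedding and $\diam\phi(B_2)\le D/3$, then $\phi$ is $\eta$-quasisymmetric on $\overline B_1$.
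\item[(ii)] If $\phi\colon S^n\to M$ is a $K$-quasiconformal homeomorphism, then $\phi\circ m$ is $\eta$-quasisymmetric for some M\"obius map $m$.
\end{itemize}
\end{lemma}

\begin{proof}
This is the modulus argument of Heinonen and Koskela \cite{HKo}. The sources are connected and all the spaces are doubling. By \cite[Theorem 10.19]{He} it is therefore enough to bound $L/l$, where $L=d(\phi z,\phi y)$, $l=d(\phi z,\phi y')$ and $|z-y|\le|z-y'|$.

For (i), take a geodesic from $\phi z$ to $\phi y'$. By Lemma \ref{lem-conn} there is also a path that avoids $B(\phi z,L/2A)$ and runs from $\phi y$ to a point outside $\phi(\overline B_2)$. Initial pieces of these two paths pull back to continua in $B_2$ that contain $z$ and $y$ respectively and have diameter at least $|z-y|/4$. By the Loewner property of the ball \cite{He}, a continuous Sobolev function equal to $0$ on one continuum and $1$ on the other has $\int|\nabla u|^n\ge c(n)>0$. Comparison with \eqref{eq-cap} bounds $L/l$.

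For (ii), choose three points of $M$ at mutual distances at least $D/2$. Choose $m$ so that their preimages are equally spaced on a great circle. Two of the three points are at distance at least $L/4$ from $\phi z$. Join $\phi y$ to both outside $B(\phi z,L/8A)$ and argue in the same way on $S^n$.
\end{proof}

\subsection{Differential Forms on the Ball}
All spaces in this subsection are taken on $B_1$, and smooth means smooth on $\overline B_1$. We write $W^{-k,n}$ for the sums of derivatives of order at most $k$ of $L^n$ functions. The Sobolev inequality gives $L^{n/2}\subset W^{-1,n}$. Since $m\,\partial v=\partial(mv)-v\,\partial m$, it follows that
\begin{align}\label{eq-mult}
\|mF\|_{W^{-1,n}}\le C\|m\|_*\|F\|_{W^{-1,n}}.
\end{align}
We quote three results.

\begin{prop}[Costabel and McIntosh \cite{CM}]\label{prop-poincare}
There is a linear operator $\cI$, lowering the degree of forms by one, such that $d\cI+\cI d=\id$ in positive degree. On functions $\cI df=f-\int\chi f$, for a fixed $\chi\in C_c^\infty(B_1)$. The operator preserves smoothness and is bounded from $W^{k,n}$ to $W^{k+1,n}$ for every integer $k$.
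\end{prop}

\begin{prop}[Uhlenbeck \cite{U}]\label{prop-uhl}
Let $a$ be a smooth $\mathfrak{so}(n)$-valued $1$-form with $\|da+a\wedge a\|_{n/2}\le\nu$, where $\nu>0$ is smaller than a dimensional constant. Then there is a smooth $U\colon\overline B_1\to SO(n)$ with $\|U^{-1}dU-a\|_n\le C\nu$.
\end{prop}

Here $U^{-1}$ is a smooth approximation of Uhlenbeck's Coulomb gauge, which lies in $W^{2,p}$ for some $p>n/2$.

\begin{prop}[Bourgain and Brezis {\cite[Theorem 5]{BB}}]\label{prop-bb}
For every smooth $1$-form $Y$ there is a smooth $1$-form $\zeta$ with $d\zeta=dY$ and $\|\zeta\|_*\le C\|Y\|_{W^{1,n}}$.
\end{prop}

The cited theorem gives a solution $Z\in W^{1,n}\cap L^\infty$ on a torus. To obtain this version, extend $Y$ smoothly to the torus and take $\zeta=Z*\varphi_t+(Y-Y*\varphi_t)$, where $\varphi_t$ is a mollifier at a small scale.

Let $\theta=(\theta^i)$ be a coframe and let $P=(P^i)$ be a column of $k$-forms. Define
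\begin{align*}
(P\diamond\theta)^{ij}=P^i\wedge\theta^j-P^j\wedge\theta^i .
\end{align*}
We identify a $1$-form $b=b^idx^i$ with the column of functions $(b^i)$. Then
\begin{align}\label{eq-diamond}
(b\diamond dx)\wedge dx=b\wedge dx .
\end{align}
Recall that $\omega\mapsto\omega\wedge\theta$ is an isomorphism from $\mathfrak{so}(n)$-valued $1$-forms to $\bR^n$-valued $2$-forms.

\begin{lemma}\label{lem-alg}
The map $P\mapsto P\diamond\theta$ is injective for $k=1,2$.
\end{lemma}

\begin{proof}
Let $k=2$ and $P\diamond\theta=0$. We do not sum over repeated indices. Wedging with $\theta^i$ gives $P^i\wedge\theta^i\wedge\theta^j=0$ for all $j$. Since $n\ge4$, it follows that $P^i\wedge\theta^i=0$, so $P^i=\theta^i\wedge\sum_{l\ne i}c^i_l\theta^l$. The equation now says that $c^i_l+c^j_l=0$ for distinct $i,j,l$. There are three indices different from $l$, so $c=0$. For $k=1$, apply this case to $\theta^l\wedge P$ for each $l$.
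\end{proof}

\section{Proof of Theorem \ref{thm-local}}\label{sec-local}

We must find coordinates in which $\cN$ is bounded by a multiple of $\epsilon$. We may assume $\epsilon\le\delta_0$, since otherwise $u=\id$ works. Let $\theta=\hat g^{1/2}dx$, which we also regard as a matrix, so that $\|\theta-I\|_*\le C\delta_0$. A \emph{gauge} is a smooth map $G=e^wU$ with $w$ real and $U\in SO(n)$. The coframe $G\theta$ defines the same conformal class as $\theta$. Put
\begin{align*}
\alpha_G=G^{-1}dG=dw\,I+U^{-1}dU,\qquad T_G=G^{-1}d(G\theta)=d\theta+\alpha_G\wedge\theta .
\end{align*}
The first lemma makes $T_G$ smaller.

\begin{lemma}\label{lem-step}
Suppose that $\epsilon$, $\|\theta-I\|_*$ and $\|\alpha_G\|_n$ are at most $\kappa$, where $\kappa$ is smaller than a dimensional constant. Then there is a gauge $G'$ with
\begin{align*}
\|T_{G'}\|_n\le C(\epsilon+\kappa\|T_G\|_n),\qquad\|\alpha_{G'}-\alpha_G\|_n\le C(\epsilon+\|T_G\|_n).
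\end{align*}
\end{lemma}

\begin{proof}
Let $\tau=\|T_G\|_n\le C\kappa$, $\nu=\epsilon+\kappa\tau$ and $a=U^{-1}dU$. Define an $\mathfrak{so}(n)$-valued form $\omega$ by $T_G=-\omega\wedge\theta$, so that $\|\omega\|_n\le C\tau$. Then
\begin{align*}
d(e^w\theta)=-(a+\omega)\wedge e^w\theta,
\end{align*}
so $a+\omega$ is the Levi-Civita connection of the coframe $e^w\theta$. Its curvature form is $W+P\diamond\theta$. Here $W$ is the Weyl curvature form, which does not depend on $w$, and $P$ is a column of $1$-forms given by the Schouten tensor. The symmetry of that tensor says that $\sum_iP^i\wedge\theta^i=0$. Since $da+a\wedge a=0$, we obtain
\begin{align*}
d\omega=P\diamond\theta+F_1,\qquad F_1=W-a\wedge\omega-\omega\wedge a-\omega\wedge\omega,\qquad\|F_1\|_{n/2}\le C\nu .
\end{align*}
By Lemma \ref{lem-alg}, $P$ is a linear function of $d\omega-F_1$ whose coefficients depend smoothly on $\theta$. Hence $\|P\|_{W^{-1,n}}\le C(\tau+\epsilon)$ by \eqref{eq-mult}. Using \eqref{eq-mult} again, we may replace $\theta$ by $dx$:
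\begin{align}\label{eq-linear}
d\omega=P\diamond dx+F,\qquad\|F\|_{W^{-1,n}}+\Bigl\|\sum_iP^i\wedge dx^i\Bigr\|_{W^{-1,n}}\le C\nu .
\end{align}

Differentiating gives $dP\diamond dx=-dF$. By Lemma \ref{lem-alg}, $\|dP\|_{W^{-2,n}}\le C\nu$. Set $b^i=\cI P^i$. Proposition \ref{prop-poincare} gives
\begin{align*}
\|b\|_n\le C(\tau+\epsilon),\qquad\|P^i-db^i\|_{W^{-1,n}}\le C\nu .
\end{align*}
By \eqref{eq-linear}, the exterior derivatives of the $1$-forms $b=b^idx^i$ and $\omega-b\diamond dx$ both have $W^{-1,n}$-norm at most $C\nu$. Put $v=\cI b$ and $\beta=\cI(\omega-b\diamond dx)$, so that $\beta$ is $\mathfrak{so}(n)$-valued. Then
\begin{align}\label{eq-split}
\|b-dv\|_n+\|\omega-b\diamond dx-d\beta\|_n\le C\nu,\qquad\|dv\|_n+\|d\beta\|_n\le C(\tau+\epsilon).
\end{align}

The connection $a+d\beta$ has curvature $a\wedge d\beta+d\beta\wedge a+d\beta\wedge d\beta$, whose $L^{n/2}$-norm is at most $C\nu$. Proposition \ref{prop-uhl} gives $U'$ with $\|U'^{-1}dU'-a-d\beta\|_n\le C\nu$. Let $G'=e^{w+v}U'$. Then $\alpha_{G'}-\alpha_G=dv\,I+d\beta$ up to an error of $L^n$-norm at most $C\nu$, which proves the second estimate. Up to errors of the same size, \eqref{eq-split} and \eqref{eq-diamond} give
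\begin{align*}
T_{G'}=(-\omega+dv\,I+d\beta)\wedge\theta=-(b\diamond dx)\wedge dx+dv\wedge dx=(dv-b)\wedge dx .
\end{align*}
The first estimate now follows from \eqref{eq-split}.
\end{proof}

Fix $\kappa$ with $C\kappa\le1/4$, where $C$ is the constant of the lemma. Start from $G=I$ and apply the lemma as long as $\|T_G\|_n>4C\epsilon$. Each step at least halves $\|T_G\|_n$, so the changes in $\alpha_G$ add up to at most a dimensional multiple of $\delta_0$. If $\delta_0$ is small, the hypotheses of the lemma therefore persist. After finitely many steps we have a gauge with
\begin{align}\label{eq-gauge}
\|\alpha_G\|_n\le C\delta_0,\qquad\|T_G\|_n\le C\epsilon .
\end{align}

\begin{lemma}\label{lem-closed}
If $\delta_0$ is small, there is a smooth $f\colon\overline B_1\to\bR^n$ with $\|\theta-G^{-1}df\|_*\le C\epsilon$.
\end{lemma}

\begin{proof}
Write $\alpha=\alpha_G$ and $d_\alpha\xi=G^{-1}d(G\xi)=d\xi+\alpha\wedge\xi$, so that $d_\alpha^2=0$. Let $T$ be a smooth $\bR^n$-valued $2$-form with $d_\alpha T=0$. Proposition \ref{prop-bb} gives $\zeta$ with $d\zeta=d\cI T$ and $\|\zeta\|_*\le C\|T\|_n$. The remainder
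\begin{align*}
T-d_\alpha\zeta=\cI dT-\alpha\wedge\zeta=-\cI(\alpha\wedge T)-\alpha\wedge\zeta
\end{align*}
is again smooth and $d_\alpha$-closed. Its $L^n$-norm is at most $C\|\alpha\|_n\|T\|_n\le\frac12\|T\|_n$.

Iterate this starting from $T_G=d_\alpha\theta$, and sum the resulting series. We get a continuous $\zeta\in W^{1,n}$ with $d_\alpha\zeta=T_G$ and $\|\zeta\|_*\le C\epsilon$. Thus $G(\theta-\zeta)$ is closed, and it equals $df$ for some $f\in C^1(\overline B_1)\cap W^{2,n}$. Since $G$ is smooth, a sufficiently close smooth approximation of $f$ in this space satisfies the estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-local}]
Write $df=G(\theta-\zeta)$ with $f$ smooth and $\|\zeta\|_*\le C\epsilon$. Then $f$ is an orientation-preserving, $2$-quasiconformal local diffeomorphism. Multiplying $G$ and $f$ on the left by a constant conformal matrix changes none of our estimates. By \eqref{eq-gauge} and the inequalities of Poincar\'e and Trudinger, we may therefore assume that $\|G-I\|_{2n}\le C\delta_0$. We also normalize $f(0)=0$. Then $\|Df-I\|_{2n}\le C\delta_0$, and Morrey's inequality gives $|f(x)-x|\le C\delta_0\le1/16$. By degree theory every point of $B_{3/4}$ has exactly one preimage. Let $u$ be the inverse of $f$ on $\overline B_{1/2}$.

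We have $G\theta=Q\,df$, where $Q=U\theta(\theta-\zeta)^{-1}U^{-1}$. This matrix satisfies
\begin{align*}
|Q-I|\le C|\zeta|,\qquad|\nabla Q|\le C|\nabla\zeta|+C|\zeta|\bigl(|\nabla\theta|+|\nabla U|\bigr),
\end{align*}
so $\|Q-I\|_*\le C\epsilon$. Composition with the quasiconformal map $u$ changes this norm by a bounded factor. Since $u^*g$ is conformal to $(Q^TQ)\circ u$, the theorem follows.
\end{proof}

\section{Preliminaries for Theorem \ref{thm-small}}\label{sec-glue}

\subsection{Transition Maps}
A nearly conformal map may stretch and rotate by unbounded amounts, so nearly conformal charts cannot simply be patched by a partition of unity. We need two lemmas. For a local diffeomorphism $\psi$ put $q(\psi)=|D^2\psi|/|D\psi|$.

\begin{lemma}\label{lem-trans}
Let $g_i,g_i'$ be metrics on an open set $\Omega\subset\bR^n$ with $\cN(g_i,\Omega')+\cN(g_i',\Omega')\to0$ for every $\Omega'\Subset\Omega$. Let $\psi_i$ be smooth embeddings that converge locally uniformly to the identity and are conformal from $g_i$ to $g_i'$. Then $q(\psi_i)\to0$ in $L^n_{\rm loc}$.
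\end{lemma}

\begin{proof}
We omit the index $i$. Let $\theta,\theta'$ be the coframes of Section \ref{sec-local}. Write $\psi^*\theta'=G\theta$ with $G=e^wU$, and put $a=U^{-1}dU$. Then
\begin{align*}
dw\wedge\theta+a\wedge\theta=\tau,\qquad\tau:=G^{-1}\psi^*d\theta'-d\theta .
\end{align*}
We have $|\tau|\le C|D\psi|\,|\nabla\theta'|\circ\psi+C|\nabla\theta|$, and a change of variables shows that the right side tends to zero in $L^n_{\rm loc}$. By \eqref{eq-diamond},
\begin{align}\label{eq-a}
|a+dw\diamond dx|\le C|\tau|+o(1)|dw| .
\end{align}
Since $D\psi=(\theta'\circ\psi)^{-1}G\theta$, it is enough to show that $dw\to0$ in $L^n_{\rm loc}$.

Suppose not. Then for every small $\kappa>0$ there are, along a subsequence, balls in a fixed compact set on which $\|dw\|_n=\kappa$. Rescale these balls to $B_1$, which does not change the norms in question. Now $da=-a\wedge a$ and $d(dw\diamond dx)=(d\partial_jw)_j\diamond dx$. So \eqref{eq-a} and Lemma \ref{lem-alg} give $\|\nabla^2w\|_{W^{-1,n}}\le C\kappa^2+o(1)$. By Proposition \ref{prop-poincare},
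\begin{align*}
\Bigl\|\partial_jw-\int\chi\,\partial_jw\Bigr\|_n\le C\kappa^2+o(1).
\end{align*}
By Lemma \ref{lem-stab}, $w=\frac1n\log J_\psi$ differs from a constant by a function that tends to zero in measure. By the Poincar\'e inequality that function also tends to zero in $L^1$. Integration by parts then gives $\int\chi\,\partial_jw\to0$. Hence $\kappa\le C\kappa^2$, which is false for small $\kappa$.
\end{proof}

The next lemma uses smoothing at a variable scale, in the spirit of Tukia and V\"ais\"al\"a \cite{TV2}.

\begin{lemma}\label{lem-interp}
For each $\delta'>0$ there is $\delta>0$ with the following property. Let $E$ be a compact subset of an open set $\Omega\subset\bR^n$. Let $\psi_i\colon\Omega\to\bR^n$ be smooth $(1+\delta)$-quasiconformal embeddings that converge locally uniformly to the identity. Then for large $i$ there are smooth $(1+\delta')$-quasiconformal local diffeomorphisms $\tilde\psi_i\colon\Omega\to\bR^n$ such that
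\begin{itemize}
\item[(i)] $\tilde\psi_i=\id$ on a neighborhood of $E$ and $\tilde\psi_i=\psi_i$ off a compact subset of $\Omega$, both sets depending only on $E$ and $\Omega$;
\item[(ii)] $\tilde\psi_i\to\id$ locally uniformly;
\item[(iii)] if the dilatations of $\psi_i$ tend to $1$ and $q(\psi_i)\to0$ in $L^n_{\rm loc}$, the same is true of $\tilde\psi_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\rho\in C_c^\infty(\Omega)$ with $0\le\rho<\frac12\dist(\cdot,\partial\Omega)$ and $|\nabla\rho|\le1$, equal to a positive constant on a neighborhood $V$ of $E$. Choose a cutoff $\xi\in C_c^\infty(V)$ equal to $1$ near $E$, and an even mollifier $\varphi$ supported in $B_1$. Put
\begin{align*}
\psi_i^\rho(x)=\int\psi_i(x+\rho(x)z)\varphi(z)\,dz,\qquad\tilde\psi_i=\xi\id+(1-\xi)\psi_i^\rho .
\end{align*}
Properties (i) and (ii) are clear. On $V$ we have $\psi_i^\rho\to\id$ in $C^\infty_{\rm loc}$, so it remains to estimate $\psi_i^\rho$. Where $\rho=0$, its first two derivatives equal those of $\psi_i$. Where $\rho>0$,
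\begin{align*}
D\psi_i^\rho(x)=\int D\psi_i(x+\rho z)(I+z\otimes\nabla\rho)\varphi(z)\,dz .
\end{align*}
Let $a$ be given by Lemma \ref{lem-stab} for the ball $B(x,\rho(x))$, with accuracy $\delta''$. Since $\int z\varphi=0$, we have $|D\psi_i^\rho(x)-a|\le C\delta''|a|$. This gives the bound on the dilatation.

Under the hypotheses of (iii) we may take $\delta''=o(1)$. Differentiating once more and using the Cauchy--Schwarz inequality gives
\begin{align*}
q(\psi_i^\rho)(x)\le C\Bigl(\fint_{B(x,\rho(x))}q(\psi_i)^2\Bigr)^{1/2}+o(1)|\nabla^2\rho(x)| .
\end{align*}
The maximal theorem on $L^{n/2}$ completes the proof.
\end{proof}

\subsection{Limits of Charts}
Let $M$ be $A$-admissible. A \emph{$\delta$-chart of size $r$ at $x$} is a smooth embedding $\phi\colon\overline B_2\to M$ with
\begin{align*}
\phi(0)=x,\qquad\cN(\phi^*g,B_2)\le\delta,\qquad\diam\phi(B_2)\le D/3,\qquad\dist(x,\phi(\partial B_{1/2}))=r .
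\end{align*}
We always take $\delta\le\delta_0$, and we assume $\delta_0$ so small that charts are $2$-quasiconformal. By Lemma \ref{lem-qs} they are uniformly quasisymmetric on $\overline B_1$. In particular
\begin{align*}
B(x,r)\subset\phi(B_{1/2})\subset\phi(\overline B_1)\subset B(x,Hr).
\end{align*}
Restricting and dilating a chart gives $\delta$-charts of every smaller size. Replacing $\phi$ by $\phi(u(\cdot/4))$, with $u$ from Theorem \ref{thm-local}, gives the following for small $\epsilon>0$:
\begin{align}\label{eq-improve}
\begin{gathered}
\text{if $x$ has a $\delta_0$-chart of size $r$ and $\|W\|_{L^{n/2}(B(x,Hr))}\le\epsilon$,}\\
\text{then $x$ has a $C\epsilon$-chart of size $r/H$.}
\end{gathered}
\end{align}

Let $(M_i,g_i,p_i)$ be pointed $A$-admissible manifolds whose diameters $D_i$ are bounded below. By Gromov's compactness theorem, a subsequence converges to a proper geodesic space $(Z,p)$. We regard $Z$ and the $M_i$ as subsets of one metric space, with Hausdorff convergence on bounded sets. For a compact $E\subset Z$ let $E_i^\sigma=\{x\in M_i:\dist(x,E)<\sigma\}$.

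\begin{prop}\label{prop-glue}
Let $Z_0\subset Z$ be open. Suppose that for every $y\in Z_0$ there is $r>0$ such that, for large $i$, all points of $M_i$ within distance $r$ of $y$ have $\delta_i$-charts of size $r$. Then the following hold along a subsequence.
\begin{itemize}
\item[(i)] If $\delta_i\to0$, then $Z_0$ is a manifold with a M\"obius atlas. For every compact $E\subset Z_0$ there are $\sigma>0$ and smooth embeddings $F_i\colon E_i^\sigma\to Z_0$ with $\sup d(F_i(x),x)\to0$. Their images contain a fixed neighborhood of $E$, and there $\cN((F_i)_*g_i)\to0$ locally in M\"obius coordinates.
\item[(ii)] There is $\delta_*=\delta_*(n,A)>0$ such that, if $\delta_i\le\delta_*$ and $E\subset Z_0$ is compact, then for some $\sigma>0$ and all large $i$ and $j$ the set $E_i^\sigma$ has a $2$-quasiconformal embedding into $M_j$.
\end{itemize}
\end{prop}

\begin{proof}
Consider charts $\phi_i$ of a fixed size whose centers converge. By uniform quasisymmetry a subsequence converges uniformly on $\overline B_1$ to an embedding $\phi$ into $Z$, and the inverses converge too. For each ball $B\subset B_1$, the set $\phi_i(B)$ contains a metric ball of fixed radius about the image of the center. Hence $\phi$ is open on $B_1$. A diagonal argument gives limit charts covering $Z_0$. If $\delta_i\to0$, their transition maps are $1$-quasiconformal, and therefore M\"obius.

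Given $E$, choose a small $r$ and limit charts $\phi_\alpha=\lim\phi_{i,\alpha}$ of size $r$, centered at the points of a maximal $r/2$-separated subset of $E$. The sets $E_\alpha=\phi_\alpha(\overline B_{1/2})$ cover $E$. By the doubling property the charts fall into at most $N=N(n,A)$ classes, in each of which the sets $\phi_\alpha(\overline B_1)$ are disjoint. In case (i) put $\phi_{i,\alpha}'=\phi_\alpha$. In case (ii) put $\phi_{i,\alpha}'=\phi_{j,\alpha}$, where $j$ tends to infinity with $i$ in an arbitrary way. The maps $F_{i,\alpha}=\phi'_{i,\alpha}\circ\phi_{i,\alpha}^{-1}$ are $(1+C\delta)$-quasiconformal, where $\delta$ is $\delta_i$ or $\delta_*$ respectively, and they converge to the identity.

We glue these maps one class at a time. Suppose that $F_i$ is defined near the union $E'$ of the sets $E_\alpha$ treated so far, and let $\alpha$ belong to the next class. The maps
\begin{align*}
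\psi_i=(\phi'_{i,\alpha})^{-1}\circ F_i\circ\phi_{i,\alpha}
\end{align*}
converge to the identity on a fixed neighborhood $\Omega\Subset B_1$ of $\phi_\alpha^{-1}(E'\cap E_\alpha)$. Replace them by the maps $\tilde\psi_i$ of Lemma \ref{lem-interp}. The modified $F_i$ agrees with $F_{i,\alpha}$ near $E'\cap E_\alpha$. So the two define a local diffeomorphism near $E'\cup E_\alpha$ that converges to the identity. By degree theory in each chart, it is injective on a smaller fixed neighborhood, and in case (i) its image contains a fixed neighborhood of $E'\cup E_\alpha$. The modifications for one class are disjoint. Thus Lemma \ref{lem-interp} is applied at most $N$ times at any point, and (ii) follows if $\delta_*$ is small.

In case (i) we also carry the statement $\cN((F_i)_*g_i)\to0$ through the induction. It is independent of the choice of M\"obius coordinates, and it holds for $F_{i,\alpha}$. If it holds for $F_i$, then Lemma \ref{lem-trans} gives $q(\psi_i)\to0$ in $L^n_{\rm loc}$. By Lemma \ref{lem-interp}(iii), $q(\tilde\psi_i)\to0$ and the dilatations of $\tilde\psi_i$ tend to $1$. The gradient of $J_{\tilde\psi_i}^{-1/n}D\tilde\psi_i$ is bounded by $Cq(\tilde\psi_i)$. Hence the push-forward of $\phi_{i,\alpha}^*g_i$ by $\tilde\psi_i$ also has $\cN\to0$ locally.
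\end{proof}

\begin{lemma}\label{lem-flat}
Suppose that $D_i\to\infty$ and that Proposition \ref{prop-glue}(i) applies.
\begin{itemize}
\item[(i)] If $Z_0=Z$, then $Z_0$ is conformally equivalent to $\bR^n$.
\item[(ii)] If $Z_0=Z\setminus\{p\}$ and the $M_i$ satisfy \textup{(A3)}, then $Z_0$ is conformally equivalent to $\bR^n\setminus\{0\}$, with $p$ corresponding to $0$.
\end{itemize}
\end{lemma}

\begin{proof}
We transport loops, paths and functions by the maps $F_i$, taken on large compact subsets of $Z_0$. Condition (A2) in case (i), and (A3) in case (ii), shows that $Z_0$ is simply connected. Lemma \ref{lem-conn} shows that $Z_0$ is connected, with one end at infinity and, in case (ii), exactly one more at $p$. The cutoffs \eqref{eq-cap}, placed at each end, show that $Z_0$ is parabolic.

Since $Z_0$ is simply connected, its M\"obius atlas develops to a conformal local diffeomorphism $Z_0\to S^n$. By Theorem \ref{thm-zorich} this map is injective and omits a totally disconnected compact set. The points of that set correspond to the ends of $Z_0$.
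\end{proof}

\section{Proof of Theorem \ref{thm-small}}\label{sec-small}

The main step is to find charts of a definite size wherever the Weyl energy is small.

\begin{prop}\label{prop-eps}
There are $\epsilon_0,H>0$, depending only on $n$ and $A$, with the following property. Let $M$ be $A$-admissible, let $R\le D$ be finite, and suppose that $\|W\|_{L^{n/2}(B(x,R))}\le\epsilon$, where $0<\epsilon\le\epsilon_0$. Then $x$ has a $C\epsilon$-chart of size $R/H$.
\end{prop}

\begin{proof}
Let $\rho(y)$ be the supremum of the sizes of the $\delta_0$-charts at $y$. Normal coordinates show that $\rho$ has a positive lower bound on each compact set. By \eqref{eq-improve}, it is enough to bound $\rho(x)/R$ from below when $\epsilon_0$ is small.

Suppose instead that there are balls $B(x_i,R_i)\subset M_i$ with $\cE(B(x_i,R_i))\to0$ and $\rho(x_i)/R_i\to0$. On $B(x_i,R_i)$ put $\beta(y)=R_i-d(x_i,y)$. Choose $p_i$ at which $\rho/\beta$ is at most twice its infimum. Then $\rho(p_i)/\beta(p_i)\to0$, and $\rho\ge\rho(p_i)/4$ on $B(p_i,\beta(p_i)/2)$. Rescale so that $\rho(p_i)=1$. Now $D_i\to\infty$. On balls about $p_i$ whose radii tend to infinity, we have $\rho\ge1/4$ and the energy tends to zero.

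By \eqref{eq-improve}, Proposition \ref{prop-glue}(i) applies with $Z_0=Z$. Lemma \ref{lem-flat} gives a conformal diffeomorphism $\Phi\colon\bR^n\to Z$ with $\Phi(0)=p$. After a dilation we may assume that $\Phi(B_{1/2})\supset\overline B(p,3)$. Take $F_i$ on a neighborhood of $\Phi(\overline B_3)$ and put $z_i=\Phi^{-1}(F_i(p_i))$, so that $z_i\to0$. For large $i$ the map $F_i^{-1}\circ\Phi(z_i+\cdot)$ is a $\delta_0$-chart at $p_i$ of size at least $2$. This contradicts $\rho(p_i)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-small}]
Suppose first that $M$ is noncompact, so that $D=\infty$. Fix distinct points $p,p'\in M$. For each large $R$, Proposition \ref{prop-eps} gives a chart at $p$ of size $R/H$. Its inverse is a uniformly quasisymmetric embedding of $B(p,R/H)$ into $\bR^n$, with dilatation at most $1+C\|W\|_{n/2}+o(1)$. Dilate these embeddings so that $p'$ is sent to the unit sphere, and let $R\to\infty$. A subsequence converges to a quasisymmetric embedding $M\to\bR^n$ with dilatation at most $1+C\|W\|_{n/2}$. It is open and proper, hence onto. Its inverse is the required map.

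Now let $M_i$ be closed and $A$-admissible, with $D_i=1$ and $\cE(M_i)\to0$. By Proposition \ref{prop-eps} we can apply Proposition \ref{prop-glue}(i) with $E=Z_0=Z$. So along a subsequence the $M_i$ are diffeomorphic to the conformally flat manifold $Z$. If they are simply connected, then $Z$ is the round conformal sphere by Kuiper's theorem. Arguing by contradiction, we obtain (i). We also obtain the following for any given $\delta>0$. If $M$ is simply connected and $\epsilon(n,A)$ is small enough, we can identify $M$ with $S^n$ so that $\cN(g,B_2)\le\delta$ in each of the two standard stereographic charts.

It remains to prove the linear bound on the dilatation. In the first chart put $h=\hat g-I$. For $|z|<1$ we have
\begin{align*}
\int_{B_1}|h(p+z)-h(p)|^n\,dp\le|z|^n\delta^n .
\end{align*}
Dividing by $|z|^n$ and integrating in $z$, we find $p\in B_1$ with
\begin{align*}
\int_{B(p,1)}\frac{|h(x)-h(p)|^n}{|x-p|^n}\,dx\le C\delta^n .
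\end{align*}
Apply a diffeomorphism that fixes $p$, has derivative $\hat g(p)^{1/2}$ there, and is $C\delta$-close to the identity in $C^2$. We may then assume that $h(p)=0$, with the same bounds up to a constant. Inversion at $p$ preserves the $L^n$-norm of gradients. It conjugates $h$ by a field of reflections whose gradient is $O(|x-p|^{-1})$. Therefore stereographic projection from $p$ gives a metric on $\bR^n$ with $\cN(g,\bR^n)\le C\delta$, and we choose $\delta$ so that $C\delta\le\delta_0$.

Apply Theorem \ref{thm-local} on $B_R$ and invert $u$. This gives embeddings $(B_{R/4},g)\to\bR^n$ with dilatation at most $1+C\|W\|_{n/2}+o(1)$. Normalize them at two points and let $R\to\infty$. The limit is a quasiconformal homeomorphism of $\bR^n$, so it extends to the sphere. Its inverse has dilatation at most $1+C\|W\|_{n/2}$ with respect to $g$. Lemma \ref{lem-qs}(ii) makes the inverse quasisymmetric after a M\"obius normalization.
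\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ricci}]
The Bishop--Gromov inequality gives (A1). Condition (A2) was used only in Lemma \ref{lem-conn} and to show that $Z$ is simply connected in Lemma \ref{lem-flat}(i).

Buser's Poincar\'e inequality \cite{Bu} and (A1) imply, by \cite[Theorem 3.3]{Ko}, that two points of $B(x,2r)\setminus B(x,r)$ can be joined in $B(x,Hr)\setminus B(x,r/H)$. By following geodesics toward $x$ we obtain Lemma \ref{lem-conn}, with the path in $B(x,HR)\setminus B(x,r/H)$. This version is sufficient for all our uses of that lemma.

In the blow-up of Proposition \ref{prop-eps}, the limit $Z$ is a parabolic M\"obius manifold and also an $\mathrm{RCD}(0,n)$ space with Euclidean volume growth. Its universal cover $\tilde Z$ is $\mathrm{RCD}(0,n)$ by \cite{MW}. Volume comparison shows that the deck group is finite, so $\tilde Z$ is parabolic. By the splitting theorem \cite{Gi} it has one end, since otherwise it would have linear volume growth. As in Lemma \ref{lem-flat}, $\tilde Z$ is conformally $\bR^n$. A finite group of similarities has a fixed point, so the deck group is trivial. The rest of the proof is unchanged.
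\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-main}

In this section every manifold is $S^n$ with a smooth metric satisfying (A1)--(A3). We first study annuli of small energy, and then argue by induction on the energy.

\subsection{Necks}
A \emph{collar} in $\cA(p;r,R)$ is a smooth $2$-quasiconformal embedding of $\{1/2\le|x|\le2\}$ into this annulus whose middle sphere $\Sigma$, the image of $\{|x|=1\}$, separates $\overline B(p,r)$ from $M\setminus B(p,R)$. The \emph{inside} of $\Sigma$ is the complementary component that contains $p$. Applying Theorem \ref{thm-gehring} twice gives the following:
\begin{align}\label{eq-match}
\begin{gathered}
\text{if $\Psi,\Psi'$ are $K$-quasiconformal embeddings of a collar into $S^n$, then $\Psi=h\circ\Psi'$ near $\Sigma$}\\
\text{for some $K'(n,K)$-quasiconformal homeomorphism $h$ of $S^n$.}
\end{gathered}
\end{align}

\begin{lemma}\label{lem-annulus}
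There are $\delta_1>0$ and $\Theta>4$, depending only on $n$ and $A$, with the following properties. Let $\cA=\cA(p;s/\Theta,\Theta s)$, where $\Theta s\le D/2$ and $\cE(\cA)\le\delta_1$.
\begin{itemize}
\item[(i)] The annulus $\cA$ contains a collar.
\item[(ii)] Let $\Psi,\Psi'\colon\cA\to S^n$ be smooth $(1+\delta_1)$-quasiconformal embeddings. Then there are a M\"obius map $m$ and a $2$-quasiconformal local diffeomorphism $\cA\to S^n$ that equals $\Psi$ where $d(p,\cdot)\le s$ and equals $m\circ\Psi'$ where $d(p,\cdot)\ge2s$.
\end{itemize}
Moreover, there are $\epsilon_1\in(0,\delta_1]$ and $L>4\Theta^2$, depending only on $n$ and $A$, such that:
\begin{itemize}
\item[(iii)] If $Ls\le D/2$ and $\cE(\cA(p;s/L,Ls))\le\epsilon_1$, then $\cA(p;s/4\Theta^2,4\Theta^2s)$ has a smooth $(1+\delta_1)$-quasiconformal embedding into $S^n$.
\end{itemize}
\end{lemma}

\begin{proof}
We argue by contradiction, with $s=1$. In each case we have a sequence in which $D_i\to\infty$ and the energy tends to zero on annuli $\cA(p_i;1/L_i,L_i)$ with $L_i\to\infty$. By Propositions \ref{prop-eps} and \ref{prop-glue}(i) and Lemma \ref{lem-flat}(ii), we may identify $Z\setminus\{p\}$ with $\bR^n\setminus\{0\}$. The embeddings $F_i$ are defined on every fixed annulus for large $i$, and their dilatations tend to $1$. They give (iii), for any fixed $\delta_1$ and $\Theta$. Their inverses on $\{1/2\le|x|\le2\}$ give (i), since a path crossing a sufficiently large fixed annulus is sent by $F_i$ to a path crossing the unit sphere.

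For (ii), the dilatations of $\Psi_i\circ F_i^{-1}$ and $\Psi_i'\circ F_i^{-1}$ tend to $1$, and their domains exhaust $\bR^n\setminus\{0\}$. After composing $\Psi_i$ and $\Psi_i'$ with M\"obius maps, we may assume that both sequences converge to the identity. Apply Lemma \ref{lem-interp} to $\Psi_i\circ(\Psi_i')^{-1}$, with $\Omega=\cA(p;5/4,7/4)\subset Z$ and $E=\{d(p,\cdot)=3/2\}$. This modifies $\Psi_i$ within $\cA(p_i;1,2)$ so that it agrees with $\Psi_i'$ near $\{d(p_i,\cdot)=3/2\}$. Use the modified map on the inner side of this set and $\Psi_i'$ on the outer side, and undo the normalization of $\Psi_i$.
\end{proof}

\begin{prop}\label{prop-neck}
Suppose that $8L^3r\le R\le D/2$ and $\cE(\cA(p;r,R))\le\epsilon_1$. Then there are collars in $\cA(p;r,Lr)$ and in $\cA(p;R/2L,R)$, and a $2$-quasiconformal local homeomorphism into $S^n$ that is defined on both collars and the region between them and is injective on each collar.
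\end{prop}

\begin{proof}
Let $s_k=4^kLr$ for $0\le k\le\ell$, where $\ell$ is the largest integer with $Ls_\ell\le R$. Let $\Psi_k$ be the embedding given by Lemma \ref{lem-annulus}(iii) at scale $s_k$. For $k=1,\dots,\ell$ in turn, use Lemma \ref{lem-annulus}(ii) at scale $s_k$ to join the current M\"obius image of $\Psi_{k-1}$ to a M\"obius image of $\Psi_k$. The joins take place in the disjoint sets $\{s_k\le d(p,\cdot)\le2s_k\}$, so the dilatations do not accumulate. The resulting map is injective on $\cA(p;s_0/\Theta^2,s_0)$ and on $\cA(p;2s_\ell,2\Theta^2s_\ell)$. Each of these annuli contains a collar by Lemma \ref{lem-annulus}(i).
\end{proof}

\subsection{Induction on the Energy}
Call a sequence of sets $U_i\subset M_i$ \emph{tame} if, along a subsequence, the $U_i$ have quasiconformal embeddings into $(S^n,g_c)$ with bounded dilatation. The bound may depend on the sequence. Consider the following statement.
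\begin{itemize}
\item[$\mathbf P(\Lambda)$:] If $D_i\ge1$ and $\cE(B(p_i,1))\le\Lambda$, then $B(p_i,t)$ is tame for some $t>0$.
\end{itemize}
By scaling, the radius $1$ may be replaced by any smaller fixed radius.

\begin{lemma}\label{lem-body}
Assume $\mathbf P(\Lambda)$. Let $D_i\ge1$ and $T>0$, and suppose that every ball of radius $1/2$ centered in $B(p_i,T+1)$ has energy at most $\Lambda$. Then $B(p_i,T)$ is tame.
\end{lemma}

\begin{proof}
Pass to a limit $(Z,p)$. By the doubling property the energies of $B(p_i,T+1)$ are bounded. We may therefore assume that the measures $|W|^{n/2}dv$ on these balls converge weakly to a finite measure $\mu$. By Proposition \ref{prop-eps} there is $\epsilon_2>0$ such that a ball of energy at most $2\epsilon_2$ has a $\delta_*$-chart of comparable size at its center. The set $S$ of points with $\mu(\{z\})\ge\epsilon_2$ is finite. After increasing $T$ slightly, we may assume that no point of $S$ is at distance exactly $T$ from $p$.

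For $z\in S\cap B(p,T)$ choose $z_i\to z$. By $\mathbf P(\Lambda)$, the balls $B(z_i,t)$ are tame for some $t>0$, along a subsequence common to all $z$. Choose $s<\min(t,1/2)/\Theta$ so small that the balls $B(z,2\Theta s)$ are disjoint and contained in $B(p,T)$, and that
\begin{align*}
\mu(\overline B(z,\Theta s)\setminus\{z\})<\delta_1 .
\end{align*}
For large $i$ the annulus $\cA(z_i;s/\Theta,\Theta s)$ contains a collar, with middle sphere $\Sigma_z$ and inside $V_z$.

Apply Proposition \ref{prop-glue}(ii) to $E=\overline B(p,T)\setminus\bigcup_zB(z,s/2\Theta)$. It embeds $E_i^\sigma$ into one fixed $M_j$, with dilatation at most $2$. This $M_j$ is a smooth metric on $S^n$, so the identity map from $M_j$ to the round sphere is quasiconformal. We obtain embeddings $\Psi\colon E_i^\sigma\to(S^n,g_c)$ with dilatation bounded independently of $i$.

On each $V_z$ use instead the embedding of $B(z_i,t)$, composed with a map $h$ from \eqref{eq-match} so that it agrees with $\Psi$ near $\Sigma_z$. This defines a quasiconformal local homeomorphism on $B(p_i,T)$ with bounded dilatation. The set $B(p_i,T)\setminus\bigcup_z\overline V_z$ is connected, so its image lies on one side of each sphere $\Psi(\Sigma_z)$. The image of $V_z$ is the other side. Hence these images are pairwise disjoint and the map is injective.
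\end{proof}

\begin{prop}\label{prop-induct}
$\mathbf P(\Lambda)$ holds for every $\Lambda$.
\end{prop}

\begin{proof}
Let $\lambda=\min(\epsilon_1,\epsilon_0^{n/2})$. Proposition \ref{prop-eps} gives $\mathbf P(\lambda)$. Let $\Lambda>\lambda$, assume $\mathbf P(\Lambda-\lambda)$, and suppose that $D_i\ge1$ and $\cE(B(p_i,1))\le\Lambda$. Put
\begin{align*}
s_i=\inf\bigl\{s:\cE\bigl(B(y,s)\cap B(p_i,1)\bigr)>\Lambda-\lambda\text{ for some }y\in B(p_i,1)\bigr\}\in(0,\infty].
\end{align*}
If $s_i\not\to0$, then $\mathbf P(\Lambda-\lambda)$ applies to a ball of fixed radius about $p_i$. Otherwise choose $y_i$ so that $B(y_i,2s_i)\cap B(p_i,1)$ has energy greater than $\Lambda-\lambda$. The rest of $B(p_i,1)$ then has energy less than $\lambda$. If $d(p_i,y_i)\not\to0$, then $\mathbf P(\lambda)$ applies to a ball of fixed radius about $p_i$.

So assume that $s_i\to0$ and $d(p_i,y_i)\to0$. After rescaling distances by $1/s_i$, all balls of radius $1/2$ within a bounded distance of $y_i$ have energy at most $\Lambda-\lambda$. By Lemma \ref{lem-body}, the sequence $B(y_i,2Ls_i)$ is tame. Next, Proposition \ref{prop-neck} applies to $\cA(y_i;2s_i,1/2)$. It gives an inner collar in $B(y_i,2Ls_i)$, an outer collar with middle sphere $\Sigma$, and a map on the region between them. By \eqref{eq-match} we can join the embedding of the small ball to this map along the inner collar. We obtain a local homeomorphism $\Psi$ into $S^n$, with bounded dilatation, that is defined near the closure of the inside $V$ of $\Sigma$ and is injective near $\Sigma$.

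Attach to $\overline V$ the component of $S^n\setminus\Psi(\Sigma)$ that contains the image of the outer side of $\Sigma$. The result is a closed connected manifold, and $\Psi$ extends by the inclusion to a local homeomorphism from it to $S^n$. This extension is a covering map, hence a homeomorphism. So $\Psi$ is injective on $V$. For large $i$ the set $V$ contains $B(p_i,1/8L)$, which proves $\mathbf P(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Suppose that no $K$ works. Then there are metrics $g_i$ of diameter $1$ that satisfy the hypotheses, and for which the least dilatation of a homeomorphism to the round sphere tends to infinity. By Proposition \ref{prop-induct} and Lemma \ref{lem-body} with $T=2$, the sequence $(S^n,g_i)$ is tame. An embedding of $S^n$ into itself is onto, so this is a contradiction. The quasisymmetry follows from Lemma \ref{lem-qs}(ii).
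\end{proof}

We end with two examples on $S^4$.

\begin{remark}
Condition (A3) cannot be omitted from the Main Theorem. Let $X$ be a Mazur manifold, so that $X$ is contractible and its double is $S^4$ \cite{Maz}. Choose $X$ so that $Y=\partial X$ is hyperbolic, which is possible by \cite{My} and hyperbolic Dehn surgery. Join two copies of $X$ by $[t,1]\times Y$ with the conformally flat metric $dr^2+r^2g_Y$. Extend this metric over the large end by a fixed metric, and over the small end by $t^2$ times a fixed metric. The resulting metrics on $S^4$ are uniformly admissible, and their Weyl energy does not depend on $t$. But essential loops of $Y$ violate (A3) as $t\to0$. So these metrics are not uniformly quasisymmetric to $g_c$.
\end{remark}

\begin{remark}
Small Weyl energy alone does not bound the dilatation. Ivan\v si\'c found five tori in $S^4$ whose complement $N$ is hyperbolic of finite volume \cite{I,Mar}. Each cusp is conformal to a flat cylinder $T^3\times[0,\infty)$. Follow this cylinder for length $j$. Then deform the flat cross-section to $S^1\times T^2_j$, where $S^1$ is a meridian of fixed length and $T^2_j$ has area $1/j$. A deformation of length $\ell$ costs energy at most $C(j)\ell^{-3}$, and we take $\ell$ large. Close off with a fixed disc times $T^2_j$, at a cost $O(1/j)$.

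This gives metrics on $S^4$ with $\cE\to0$. If they were uniformly quasiconformal to $g_c$, a limit would embed $N$ quasiconformally in $S^4$. Since $N$ is parabolic, the complement of the image would have zero capacity, and hence Hausdorff dimension zero. Then $N$ would be simply connected, which is false.
\end{remark}

\end{document}
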